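\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\hot}{\mathbin{\widehat\otimes}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GSp}{GSp}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Spec}{Spec}
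\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title[Polynomial bounds for isogeny classes]{A polynomial bound for the number of isogeny classes of abelian varieties with good reduction outside $N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove unconditionally that the $g$-dimensional abelian varieties over $\Q$ with good reduction outside $N$ fall into at most $N^{C(g)}$ isogeny classes, and we give the corresponding bound over every number field. The bound comes from class numbers of definite unitary groups, even though the abelian varieties being counted are not known to be automorphic.
\end{abstract}

\maketitle

\section{Introduction}

We make Faltings' finiteness theorem for isogeny classes polynomial in the primes of bad reduction. The argument applies to cohomology in any degree. For integers $w,b\ge 0$ and $N\ge 2$, let $\mathcal M_{w,b}(N)$ be the set of isomorphism classes of $G_\Q$-representations $H^w(X_{\overline\Q},\Q_\ell)^{\rm ss}$ of dimension at most $b$, where $X$ runs over the smooth proper schemes over $\Z[1/N]$. By the Weil conjectures, the size of this set does not depend on $\ell$.

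\begin{theorem}\label{thm:main}
There is a constant $C=C(w,b)$ such that $\#\mathcal M_{w,b}(N)\le N^{C}$ for all $N\ge2$.
\end{theorem}

These representations are not known to be even potentially automorphic, so we cannot count them by counting automorphic forms directly. We use automorphic forms to bound the degree of a deformation space instead. To each representation we attach an irreducible symplectic one. After perturbing a presentation of the Galois group by boundedly many parameters, this representation lies on a finite cover of parameter space. Where the parameters are switched off, the cover becomes a family of ordinary Galois representations, and we bound its degree by a class number of size $N^{O(1)}$. Such a cover has at most $(N\ell^J)^{O(1)}$ integral points modulo $\ell^J$, and our representations are already distinct for some $J=O(\log N)$.

Taking $w=1$ gives the following.

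\begin{corollary}\label{cor:av}
Let $K$ be a number field of degree $d$, and let $g\ge1$. There is a constant $C=C(g,d)$ for which the following hold.
\begin{enumerate}
\item For every finite set $S$ of primes of $K$, the $g$-dimensional abelian varieties over $K$ with good reduction outside $S$ form at most $\bigl(2|\Delta_K|\prod_{\fp\in S}{\rm N}\fp\bigr)^{C}$ isogeny classes.
\item For $X\ge1$, those whose conductor has norm at most $X$ form at most $(2|\Delta_K|X)^C$ isogeny classes.
\end{enumerate}
\end{corollary}

Finiteness is due to Faltings \cite{Fal}; see also Deligne \cite{Del}. Their argument records traces at a set of test primes, and together with the effective Chebotarev theorem it gives a bound of the shape $\exp(N^{O(1)})$. Polynomial bounds were known in special cases. For elliptic curves over $\Q$ of conductor $N$, Brumer and Silverman \cite{BS} obtained $O(N^{1/2+\epsilon})$ from integral points on Mordell curves, and the exponent was lowered in \cite{HV,BSTTTZ}. For abelian varieties of $\GL_2$-type over $\Q$, von K\"anel \cite{vK} obtained a polynomial bound from modularity. Duke and Kowalski \cite{DK} showed how to count by the large sieve when automorphy is available. We know of no unconditional polynomial bound in the literature even for abelian surfaces over $\Q$. Corollary \ref{cor:av} has no hypothesis on endomorphisms, on Galois images, or on the type of reduction.

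We have no control over the image of Galois modulo $\ell$, so we need an automorphy lifting theorem that allows any residual image (Proposition \ref{prop:lift}). The closest earlier results of this kind are those of Skinner--Wiles \cite{SW}, Thorne \cite{Tho15,Tho26} and Dotto--Thorne \cite{DT}. Our proof uses Taylor--Wiles primes chosen without regard to the residual image, as in \cite{NT,Tho22}. It also uses patched Galois groups as in \cite{DT}, and a lifting argument in the spirit of \cite{FKP}. The use of a Steinberg place to force irreducibility is from \cite{Tho15}, and the comparison of ramification types is Taylor's \cite{Tay}. Allen and Calegari \cite{AC} earlier proved finiteness statements by viewing a locally trivial representation as an ordinary one.

\begin{remark}
The exponent produced by the proof is very large, and we have not tried to compute it. The method does not bound heights, nor the number of isomorphism classes inside an isogeny class.
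\end{remark}

\section{Proof of the results}

Let $n\ge4$ be even, and let $\ell>n+1$ be a prime that is large in terms of $n$. We write $\varepsilon$ for the $\ell$-adic cyclotomic character and fix an isomorphism $\overline\Q_\ell\cong\mathbb C$. Let $\OO$ be the ring of integers of a finite extension of $\Q_\ell$, with uniformizer $\varpi$ and residue field $k$. The constant $C$ may change from line to line.

Fix an elliptic curve $E/\Q$ with complex multiplication by $\Q(\sqrt{-7})$, and put $K_0=\Q(i,E[\ell])$. A totally real field $F^+$, with its CM extension $F=F^+(i)$, is \emph{standard} if it satisfies three conditions:
\begin{itemize}
\item $F^+$ has even degree and is linearly disjoint from $K_0$;
\item $F/F^+$ is unramified at all finite places, and split at the sets $S_\ell$ and $S_3$ of places above $\ell$ and $3$;
\item $|S_3|$ is even, $\zeta_\ell\in F_v^+$ for $v\in\Sigma:=S_\ell\cup S_3$, and $[F^+_v:\Q_\ell]>n^2$ for $v\in S_\ell$.
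\end{itemize}
Put $G_\infty=G_{F(\zeta_{\ell^\infty})}$. For standard $F$ we have $[F(\zeta_\ell):F]=\ell-1$, and $E[\ell]$ is absolutely irreducible on $G_\infty$. If $v$ splits in $F$, we choose a place above it and write $I_v\subset G_v\subset G_F$ for the inertia and decomposition groups.

\subsection{Polarized representations and local conditions}

A \emph{polarized representation} is a continuous, finitely ramified representation $r:G_F\to\GL_n(A)$ with a perfect symmetric pairing such that
\[
\langle r(\sigma)x,r(c\sigma c)y\rangle=\varepsilon^{1-n}(\sigma)\langle x,y\rangle,
\]
where $c$ is a complex conjugation. Equivalently, it is a homomorphism from $G_{F^+}$ to the group $\mathcal G_n(A)$ of \cite[\S2.1]{CHT} with multiplier $\varepsilon^{1-n}$. Thus $\ad r=M_n(A)$ is a $G_{F^+}$-module. A homomorphism $G_{F^+}\to\GSp_n(A)$ with multiplier $\varepsilon^{1-n}$ gives a polarized representation.

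\begin{lemma}\label{lem:lattice}
A polarized or symplectic representation over a local field of residue characteristic $\ell$ has a self-dual stable lattice after a ramified quadratic extension. After a further extension it has one with semisimple reduction. A semisimple polarized representation over $\overline k$ is determined up to conjugacy by its trace.
\end{lemma}

\begin{proof}
Let $L$ be a stable lattice. If $\varpi'$ is a uniformizer of the quadratic extension, then $\sum_j(\varpi'^jL\cap\varpi'^{-j}L^*)$ is self-dual. To make the reduction semisimple, choose a maximal flag of stable isotropic subspaces in it. Then conjugate by the associated cocharacter, evaluated at an element of small positive valuation. Finally, two pairings on one semisimple representation differ by a self-adjoint automorphism, and this has a square root that is a polynomial in itself.
\end{proof}

For $v\in S_\ell$ put $d_v=[F_v^+:\Q_\ell]$ and $\Lambda_v=\OO[[(\OO_{F_v^+}^\times/{\rm tors})^n]]$. Let $\psi_{v,1},\dots,\psi_{v,n}:I_v\to\Lambda_v^\times$ be the universal characters, and let $\Lambda=\widehat\bigotimes_v\Lambda_v$. We call points of $\Lambda$ \emph{weights}. A representation $y$ of $G_v$ over a field is \emph{ordinary} of a given weight if, over the algebraic closure, it has a stable full flag on whose graded pieces $I_v$ acts by the $\psi_{v,i}$. It then satisfies
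\begin{equation}\label{eq:ord}
\det(X-y(\sigma))=\prod_i(X-\psi_{v,i}(\sigma)),\qquad \prod_{i=1}^n\bigl(y(\sigma_i)-\psi_{v,i}(\sigma_i)\bigr)=0
\end{equation}
for all $\sigma,\sigma_i\in I_v$. We need two facts about this condition.

First, the ordinary lifts of the trivial representation are the points of a reduced $\OO$-flat $\Lambda_v$-algebra $R_v^{\rm ord}$. It is geometrically integral of dimension $1+n^2+d_vn(n+1)/2$ \cite[\S3.3, especially Proposition 3.14]{Tho15}.

Second, consider an Artinian local ring in whose residue field the $\psi_{v,i}$ are distinct. Over such a ring, \eqref{eq:ord} is equivalent to the existence of the flag, which is unique. Indeed, the image of the group algebra of $I_v$ contains rank one idempotents $e_i$ attached to the $\psi_{v,i}$, and the second equation gives $e_iy(\sigma)e_j=0$ for $i>j$. If also $\psi_{v,i}/\psi_{v,j}\ne\varepsilon$ for $i\ne j$, then local duality shows that these lifts are unobstructed. They have $n^2+d_vn(n+1)/2$ parameters, counting the weight.

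For $v\nmid\ell$, let $\varphi_v$ be an arithmetic Frobenius element and let $\tau_v$ generate tame inertia. Assume $q_v\equiv1\pmod\ell$. Lifts of the trivial representation are then points of the $\OO$-scheme
\[
\cT_v=\{(\varphi,\tau)\in\GL_n^2:\varphi\tau=\tau^{q_v}\varphi\}.
\]
This is a flat complete intersection of relative dimension $n^2$ \cite[Theorem 2.5]{Sho}. By B\'ezout's theorem, the components of its special fiber have multiplicity at most $(q_v+1)^{n^2}$. For a parameter $u$, consider the equations
\begin{equation}\label{eq:st}
\det(X-\varphi)=\prod_{i=0}^{n-1}(X-\alpha u^i),\qquad(\tau-1)^n=0,\qquad\varphi(\log\tau)\varphi^{-1}=u\log\tau,
\end{equation}
where $\alpha=\tr\varphi/(1+u+\dots+u^{n-1})$. For $u=q_v$ they define a smooth subscheme of $\cT_v[1/\ell]$ of dimension $n^2$. We call the points of its closure $\cT_v^{\rm St}$ \emph{Steinberg}. Next fix $n$ distinct $\ell$-th roots of unity. Let $\cT_v^\chi$ be the closure of the locus in $\cT_v[1/\ell]$ where these are the eigenvalues of $\tau$. By \cite[\S3]{Tay} and \cite[\S3.3]{Tho15}, the following hold after completing at the trivial representation over $k$:
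\begin{itemize}
\item the ring $R_v^{\rm St}$ of $\cT_v^{\rm St}$ is geometrically integral;
\item the special fibers of $\cT_v^\chi$ and $\cT_v$ have the same support.
\end{itemize}

A weight in characteristic zero is \emph{dominant} if the $\psi_{v,i}$ are algebraic and, for each embedding, their Hodge--Tate weights increase with $i$ in steps of at least $2$. Here $\varepsilon$ has weight $-1$. Dominant weights are Zariski dense in $\Spec\Lambda$. A polarized representation is \emph{automorphic} if it comes from a regular algebraic, conjugate self-dual, cuspidal representation of $\GL_n(\mathbb A_F)$.

\begin{lemma}\label{lem:rigid}
Let $r$ be automorphic, ordinary of dominant weight $\kappa$, and absolutely irreducible on $G_\infty$. Then every first order polarized deformation of $r$ that satisfies \eqref{eq:ord} with weight $\kappa$ is trivial.
\end{lemma}

\begin{proof}
The deformation is ordinary, hence de Rham \cite[Lemma 3.1.4]{GG}. Since $r$ is pure, we have $H^1_f=H^1$ for $\ad r$ at places away from $\ell$, and $H^1_f=H^1_g$ above $\ell$. So the deformation lies in $H^1_f(F^+,\ad r)$. By \cite[Theorem A]{Tho22}, this group vanishes whenever $r$ is automorphic and $r|_{G_\infty}$ is irreducible.
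\end{proof}

Let $\bar r$ be a polarized representation over $k$. We call the pair $(F,\bar r)$ \emph{good} if $F$ is standard, $\bar r|_{G_v}$ is trivial for $v\in\Sigma$, and $\tr\bar r$ lifts to the trace of an automorphic representation coming from an ordinary $\pi$ that is an unramified twist of Steinberg above $3$. There is no condition on the image of $\bar r$.

For a finite set $S\supset\Sigma$, we write $\Gamma_S$ for the Galois group over $F^+$ of the maximal pro-$\ell$ extension of $F(\bar r,\zeta_\ell)$ unramified outside $S$. A superscript $0$ denotes the subgroup fixing $F$. We use two basic facts about pseudocharacters \cite{Che}. Their universal deformation rings are Noetherian for topologically finitely generated groups. On the absolutely irreducible locus they come \'etale locally from representations, which are unique up to conjugacy.

\subsection{Passing to a symplectic representation}\label{sec:W}

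Let $M$ be totally real. Let $V$ be a continuous semisimple representation of $G_M$ of dimension at most $m$, either over $\Q_\ell$ or over an algebraic closure of $k((t))$. Assume that $\ell$ is large in terms of $m$. Let $H$ be the Zariski closure of the image, and suppose that $H^\circ$ is not a torus.

Let $\mathfrak h$ be the Lie algebra of the adjoint group $H^\circ_{\rm ad}$, and let $j$ be its number of positive roots. The sum of the positive roots occurs once as a highest weight in $\bigwedge^j\mathfrak h$. Let $W$ be the corresponding irreducible summand. By uniqueness, $W$ is defined over the ground field, is stable under $H$, and is nondegenerate for the Killing form. The group $H^\circ_{\rm ad}$ acts faithfully on $W$, and $3\le\dim W\le2^{m^2}$. Put
\begin{equation}\label{eq:rho}
n=2\dim W,\qquad\rho_V=W\otimes_{\Z_\ell} T_\ell E(-n/2).
\end{equation}
This representation is symplectic with multiplier $\varepsilon^{1-n}$.

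If $F^+\supset M$ is standard, then $\rho_V$ is absolutely irreducible on $G_\infty$. Indeed, $H^\circ_{\rm ad}$ is perfect, while Galois acts on $T_\ell E$ through a solvable group. So the Zariski closure of $G_\infty$ in $\GL(W)\times\GL_2$ contains $H^\circ_{\rm ad}\times1$, and $G_\infty$ acts irreducibly on the second factor.

\subsection{Potential automorphy over a small field}

\begin{proposition}\label{prop:pot}
Let $M$ be totally real and linearly disjoint from $K_0$. There is a totally real field $M_0\supset M$, depending only on $(M,n,k)$ and linearly disjoint from $K_0$, with the following property. Let $L\supset M_0K_0$ be a finite Galois extension of $\Q$ unramified outside $N$, where $6\ell\mid N$. Let $\bar\rho:\Gal(L/M)\to\GSp_n(k)$ have multiplier $\varepsilon^{1-n}$. Then there is a totally real $F^+\supset M_0$ such that
\begin{enumerate}
\item $(F,\bar\rho|_{G_{F^+}})$ is good;
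\item $F^+$ is linearly disjoint from $L$ over $M_0$, and the places of $F^+$ dividing $N$ split completely in $LF^+$;
\item $[F^+:\Q]\le C$ and $|\Delta_{F^+}|\le N^C$, where $C$ depends only on $M,n,k$ and $[L:\Q]$.
\end{enumerate}
\end{proposition}

\begin{proof}
We recall what is constructed from the Dwork family in the proof of \cite[Theorem 3.1.2]{BLGGT}, using \cite[\S\S4--5]{BLGHT}. There are a field $M_0$ as above, a finite extension $M_1/M_0$, a prime $\ell'\nmid3\ell$, and an open subset $T$ of the $t$-line over $M_0$, with two properties.
\begin{enumerate}
\item[(a)] Each $\bar\rho$ defines a geometrically connected finite \'etale cover $T_{\bar\rho}\to T$, which has real points at every real place. Over the field cut out by $\bar\rho$ it becomes isomorphic to one fixed cover, and the descent data come from a fixed finite set.
\item[(b)] Let $F^+\supset M_0$ be totally real and linearly disjoint from $M_1$ over $M_0$. Suppose that $T_{\bar\rho}$ has an $F^+$-point with $v(t)<0$ for all $v\mid3\ell$ and $v(t)>0$ for all $v\mid\ell'$. Then $\bar\rho|_{G_{F^+}}$ comes, up to semisimplification, from an ordinary, self-dual, cuspidal representation of $\GL_n(\mathbb A_{F^+})$ of weight $0$ that is an unramified twist of Steinberg above $3\ell$.
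\end{enumerate}
In \cite{BLGGT} the condition $v(t)<0$ is imposed only above $\ell$. It gives the Steinberg representation above $3$ in the same way, once the degree of the Dwork family is chosen prime to $3$. We have to find a point as in (b) with polynomial bounds. After enlarging $L$ and $N$ by fixed amounts, we may assume $M_1\subset L$.

We first arrange the local conditions. For each $p\mid N$, choose an extension $L'_p$ of a completion of $L$ at $p$, of bounded degree greater than $n^2$ over $\Q_p$. Let $m$ be twice a common multiple of these degrees. By Krasner's lemma, a congruence modulo $p^C$ on a monic $P\in\Z[X]$ of degree $m$ forces $\Q_p[X]/P$ to be a product of copies of $L'_p$. We also require $P$ to be Eisenstein at a prime dividing $N+1$. These congruences have a solution of height at most $N^C$ with only real roots, obtained by approximating $\prod_{j=1}^m(X-jN^{C'})$ for a large $C'$. Let $F_1$ be the field defined by $P$. The Eisenstein condition makes it linearly disjoint from $L$.

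Let $X$ be the smooth compactification of $T_{\bar\rho}$, and let $D$ be the polar divisor of $t$. For each place $v\mid3\ell\ell'\infty$ of $M_0$, define an open set $\Omega_v\subset H^0(X_{M_{0,v}},m'D)$ as follows. A section lies in $\Omega_v$ if its zeros lie in $T_{\bar\rho}$ and
\begin{itemize}
\item for finite $v$, they satisfy the inequality in (b);
\item for real $v$, they are real and distinct.
\end{itemize}
For finite $v$, the set $\Omega_v$ contains $(t-a)^{m'}$ for suitable $a$. For real $v$, it is nonempty when $m'$ is sufficiently divisible \cite[\S3]{MB}. There are only finitely many possibilities for the restriction of $\bar\rho$ to these places. So we may fix $m'$, an element $f_v\in\Omega_v$, and a ball around $f_v$ inside $\Omega_v$, all from a finite list.

Over $L$, the space $H^0(X,m'D)$ has a fixed basis, in which Galois acts semilinearly through matrices from a fixed finite set. Since $|\Delta_L|\le N^C$, the ring $\OO_L$ has a basis of size at most $N^C$. We can therefore approximate all the $f_v/[L:M_0]$, to any fixed accuracy, by one vector over $L$ of height at most $N^C$. Its trace is a function $f$ on $X$ over $M_0$ of height at most $N^C$, and $f-a\in\Omega_v$ for every $v$ whenever $a\in\Q$ is small enough at $3\ell\ell'\infty$. This holds for $a=e/(1+e^2z)$, where $e$ is a fixed power of $3\ell\ell'$ and $z$ is any positive integer.

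View $X\otimes_{M_0}LF_1$ as an irreducible curve over $\Q$. Through $f$ it covers the $z$-line, and it has a plane model of bounded degree and height at most $N^C$. The effective Hilbert irreducibility theorem \cite{SZ} gives a positive integer $z\le N^C$ over which the fiber is irreducible. The fiber of $X$ is then the spectrum of a totally real field $F_2$ that is linearly disjoint from $LF_1$ over $M_0$. It has bounded degree and discriminant at most $N^C$.

Take $F^+=F_1F_2$. It is standard by the choice of $F_1$, and (b) applies. The resulting representation stays cuspidal over $F$ because it is Steinberg above $3$.
\end{proof}

\subsection{Lifting without residual hypotheses}

\begin{proposition}\label{prop:lift}
Let $(F,\bar r)$ be good, and let $\OO_1$ be $\OO$ or $k[[t]]$. Let $r_1$ be a polarized representation over $\OO_1$ whose trace lifts $\tr\bar r$. Assume that $r_1|_{G_\infty}$ is absolutely irreducible over the fraction field. Assume also that $r_1$ is ordinary at $S_\ell$, is Steinberg at $S_3$, and has finite inertial image elsewhere.
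\begin{enumerate}
\item If $\OO_1=\OO$ and the weight is dominant, then $r_1$ is automorphic.
\item If $\OO_1=k[[t]]$ and the weight is trivial, then $r_1$ has finite image.
\end{enumerate}
\end{proposition}

We will put $r_1$ and an automorphic representation on one irreducible family, at the cost of auxiliary ramification. Lemma \ref{lem:rigid} then shows that the whole family is automorphic.

\begin{proof}
We enlarge $\OO$ as needed. Call a totally real solvable extension of $F^+$ \emph{permissible} if it is split at $\Sigma$ and linearly disjoint from the field cut out by $K_0$, $\varepsilon$ and the representations at hand. This disjointness can be checked on a finite subextension. Permissible extensions exist with any prescribed behavior at finitely many places outside $\Sigma$ \cite[Lemma 4.1.2]{CHT}. By solvable descent \cite[Lemma 2.2.2]{BLGGT}, we may make finitely many of them.

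\smallskip
\emph{Step 1: an automorphic point.} Let $G/F^+$ be the definite unitary group attached to a division algebra ramified exactly above $S_3$, quasi-split at the other finite places. We use its Hida theory \cite[\S2]{Ger}, \cite[\S4]{Tho15}, with maximal level at $S_3$. The group $G(F^+)$ has no element of order $\ell$, since $[F(\zeta_\ell):F]>n$. So at every tame level, the dual of the space of ordinary forms, localized at $\tr\bar r$, gives a finite free $\Lambda$-module. Its Hecke algebra carries a conjugate self-dual pseudocharacter that satisfies \eqref{eq:ord}. Its specializations at dominant weights are classical and cuspidal.

After a permissible extension, the given $\pi$ has Iwahori fixed vectors at its ramified places outside $\Sigma$, and these places are split in $F$ with $q_v\equiv1\pmod\ell$. Twisting the Iwahori level by $n$ distinct characters of order dividing $\ell$ does not change the space of forms modulo $\varpi$. So there is an automorphic $r_2$ lifting $\tr\bar r$ that is ordinary of dominant weight, is Steinberg at $S_3$, and has finite inertial image elsewhere.

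After another permissible extension, $r_1$ and $r_2$ are unramified outside $\Sigma$. By Lemma \ref{lem:lattice}, we may assume that both reduce to the same semisimple $\bar r$.

By local-global compatibility, $r_2(G_\infty)$ contains a regular unipotent element. Its Zariski closure is reductive, so it contains a principal $\SL_2$. Therefore this closure acts irreducibly, and it is generated by its identity component and scalars. In particular, every nonempty open subset of $G_\infty$ contains an element at which $r_2$ has distinct eigenvalues.

Let
\[
B=\Bigl(\widehat\bigotimes_{v\in S_\ell}R_v^{\rm ord}\hot\widehat\bigotimes_{v\in S_3}R_v^{\rm St}\Bigr)[[Z]].
\]
This is a domain \cite[Lemma 3.3]{BLGHT}. Let $\fm$ be its maximal ideal, and let $y_v$ be the universal local lifts over $B$. The restrictions of $r_1$ and $r_2$ to $\Sigma$, with a suitable image for $Z$, define a surjection $B\to\OO_1\times_k\OO$. Its kernel is $\ft=\fp_1\cap\fp_2$, where $\fp_i$ is the prime belonging to $r_i$. The pair $r_0=(r_1,r_2)$ is a polarized representation over $B/\ft$. Put $\ft_j=\fm^j\ft$. We keep $B$ fixed under later permissible extensions, and each new place above $v$ inherits $y_v$.

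\smallskip
\emph{Step 2: lifting to finite order.} In Steps 2 and 3, a \emph{lift} of $r_0$ comes with matrices $\alpha_v\equiv1\pmod\ft$ that conjugate its restriction to $G_v$ into $y_v$, for each $v\in\Sigma$. We claim that for every $j$, after permissible extensions, there is a lift $r$ over $B/\ft_j$ that is unramified outside $\Sigma$, such that the $B$-span of $r(G_\infty)$ contains $\ft M_n$.

It is enough to lift across an ideal $I\cong k$. Allow ramification in a finite set $T\supset\Sigma$. By Poitou--Tate duality, the obstruction is a linear form on the classes in $H^1(\Gamma_T,(\ad\bar r)^\vee(1))$ that are trivial at $T\setminus\Sigma$. For large $T$, these are exactly the classes inflated from $\Gal(F(\bar r,\zeta_\ell)/F^+)$ that vanish on all cyclic subgroups. A permissible extension of degree $\ell$ leaves this group unchanged and multiplies the linear form by $\ell$. So the obstruction dies.

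The same classes vanish at places that split completely in $F(\bar r,\zeta_\ell)$. Hence we may also prescribe ramified local lifts at $n^2$ such places. We choose them so that their inertia groups, which lie in $G_\infty$, map to elements $1+X$ with $X$ running through a basis of $IM_n$. A further permissible extension removes the new ramification. This proves the claim.

Both $r_1$ and $r_2$ are absolutely irreducible on $G_\infty$, so the span of $r_0(G_\infty)$ has finite index in $M_n(B/\ft)$. Thus there is an integer $c_0\ge1$, independent of $j$, such that the span of $r(G_\infty)$ contains $\fm^{c_0}M_n$.

\smallskip
\emph{Step 3: lifting to all orders.} Put $c_1=6c_0$, $e=2c_1$ and $\fa=\fm^{c_1}=(x_1,\dots,x_s)$. Let $K_j$ be the kernel of the surjection $(x_i):\ft_{j-c_1}^{\oplus s}\to\ft_j$. By the Artin--Rees lemma, there is $j_0\ge3e$ with $K_j=\fa K_{j-c_1}$ for all $j\ge j_0$. Apply Step 2 with $j=j_0$. The field $F$ and the lift $r$ are fixed from now on.

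For a finite $B/\fm^{2e}$-module $I$, identify $(\ad r\otimes I)^\vee$ with $M_n(I^\vee)$ by the trace pairing. All cocycles $\Gamma_\Sigma\to M_n(I^\vee)(1)$, for all such $I$, factor through one finite quotient. Choose $\varphi_1,\dots,\varphi_h\in G_\infty$ covering the image of $G_\infty$ in that quotient, such that each $r_2(\varphi_i)$ has distinct eigenvalues. For each large $\nu$, choose a set $Q_\nu$ of $h$ places that split completely in $F(\zeta_{\ell^{2\nu}})$, with Frobenius elements tending to the $\varphi_i$ in $\Gamma_\Sigma$.

We claim that $r_0$ has a lift $r^{(\nu)}$ over $B/\ft_\nu$ that is unramified outside $\Sigma\cup Q_\nu$ and satisfies
\begin{equation}\label{eq:lambda}
r^{(\nu)}(\tau_v)=1+\lambda_vr^{(\nu)}(\varphi_v),\qquad\lambda_v\in\ft_{2e},\qquad v\in Q_\nu.
\end{equation}

Condition \eqref{eq:lambda} is locally unobstructed up to $B/\ft_{2\nu}$, because the right side commutes with $r^{(\nu)}(\varphi_v)$ and has order dividing $q_v-1$. Its tangent condition with coefficients in $I$ consists of the cocycles $z$ with $z(\tau_v)\in r(\varphi_v)\otimes I$.

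Let $\bH^i(I)$ be the cohomology of the Selmer complex of $\ad r\otimes I$ with this condition at $Q_\nu$ and with compact supports at $\Sigma$. This is a $\delta$-functor in $I$, and $\bH^4=0$. The obstruction to lifting across a square-zero ideal $I$ lies in $\bH^2(I)$, functorially in the extension. Poitou--Tate duality \cite{Nek} describes the top two groups. The dual of $\bH^3(I)$ is $H^0(F^+,M_n(I^\vee)(1))$. The dual of $\bH^2(I)$ consists of the classes $\sigma\in H^1(\Gamma_\Sigma,M_n(I^\vee)(1))$ with $\tr(\sigma(\varphi_i)r(\varphi_i))=0$ for all $i$.

We show that $\fa$ kills both groups. Multiplication by $\fm^{c_0}$ sends the $G_\infty$-invariants of $M_n(I^\vee)(1)$ into the scalar matrices. The scalars have no cohomology under $\Gal(F(\zeta_{\ell^\infty})/F^+)$, because $\zeta_\ell\notin F$. This settles $\bH^3$. For $\bH^2$, it remains to show that $\fm^{5c_0}$ kills the restriction of $\sigma$ to $G_\infty$.

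This is a quantitative form of Carayol's lemma \cite{Car}. Let $\cA\subset M_n(B/\fm^{2e})$ be the span of $r(G_\infty)$. The formula $\partial(g)=\sigma(g)r(g)$ defines a derivation of $B[G_\infty]$, and $\tr\partial=0$ by the choice of the $\varphi_i$. If $r(x)=0$, then $\tr(\partial(x)r(x'))=\tr\partial(xx')=0$ for all $x'$, so $\fm^{c_0}\partial(x)=0$. Thus $a_1\partial$ factors through $\cA$ for $a_1\in\fm^{c_0}$. For $a_2,\dots,a_5\in\fm^{c_0}$, consider
\[
a_4a_5\sum_ia_2E_{i1}\otimes a_3E_{1i}\in\cA\otimes\cA,
\]
where the $E_{ij}$ are the matrix units. This element commutes with $\cA$, and its image under multiplication is $a_2a_3a_4a_5$. Hence $a_1\cdots a_5\partial$ is inner, as required.

Now suppose that we have a lift satisfying \eqref{eq:lambda} over $B/\ft_j$, with $j_0\le j<\nu$. Let $o\in\bH^2(\ft_j/\ft_{j+e})$ be the obstruction to lifting it to $B/\ft_{j+e}$. For $i\in\{j,j-c_1\}$ there are exact sequences
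\[
0\to K_i/K_{j+e}\to(\ft_{i-c_1}/\ft_{j+c_1})^{\oplus s}\to\ft_i/\ft_{j+e}\to0.
\]
The map $\bH^3(K_j/K_{j+e})\to\bH^3(K_{j-c_1}/K_{j+e})$ is zero, since $K_j=\fa K_{j-c_1}$ and $\bH^3$ is right exact and killed by $\fa$. So the image of $o$ in $\bH^2(\ft_{j-c_1}/\ft_{j+e})$ comes from a tuple $(o_i)$ in $\bH^2(\ft_{j-e}/\ft_{j+c_1})$. The image of $o$ in this last group is then $\sum x_io_i=0$.

It follows that our lift, reduced modulo $\ft_{j-e}$, extends to $B/\ft_{j+1}$. This changes nothing modulo $\ft_{2e}$, so the functors $\bH^i$ stay the same. The claim follows by induction.

\smallskip
\emph{Step 4: patching.} The groups $\Gamma_{\Sigma\cup Q_\nu}$ have boundedly many generators. For each $a$, divide them by the intersection of their open subgroups of index at most $a$, and take the limit along a fixed nonprincipal ultrafilter in $\nu$. Let $\Gamma_*$ be the inverse limit over $a$.

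The group $\Gamma_*$ receives the groups $G_v$ for $v\in\Sigma$. It contains commuting pairs $\varphi_i,\tau_i$, and its quotient by the normal closure of the $\tau_i$ is $\Gamma_\Sigma$. The $r^{(\nu)}$ converge to a lift $r_B:\Gamma_*\to\mathcal G_n(B)$ of $r_0$, with $r_B(\tau_i)=1+\lambda_ir_B(\varphi_i)$ and $\lambda_i\in\ft$. The $\lambda_i$ and the weights of the $y_v$ make $B$ an algebra over the power series ring $\mathcal S=\Lambda[[\lambda_1,\dots,\lambda_h]]$.

We now impose the same relation on automorphic forms. Let $H$ be the Hida module of maximal tame level. Let $H_\nu$ be the one whose level at $v\in Q_\nu$ is the kernel of the map from the Iwahori subgroup to $(k_v^\times/\ell^\nu)^n$. Put $\Delta=\prod_v(k_v^\times/\ell^\nu)^n$. Then $H_\nu$ is free over $\Lambda[\Delta]$, and its coinvariants form the module of Iwahori level.

The quadratic relations in the local Hecke algebra are $T_s^2=q_v+T_s\sum_{z\in k_v^\times}\alpha^\vee(z)$, where $\alpha^\vee$ is the coroot of $s$ \cite[Theorem 2.2]{Vig}. Since $\ell^{2\nu}\mid q_v-1$, they become $T_s^2=1$ modulo $\ell^\nu$. So modulo $\ell^\nu$ the Hecke algebra is the group algebra of $(\Z\times\Z/\ell^\nu)^n\rtimes S_n$. Let $U_{ij}$ and $\delta_{ij}$ be the elements corresponding to $\varphi_i$ and $\tau_i$ in the $j$-th coordinate. Symmetric polynomials in them are central. By local-global compatibility, the Hecke pseudocharacter $T$ satisfies
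\begin{equation}\label{eq:lgc}
T(\varphi_i^a\tau_i^{a'})=\sum_jU_{ij}^a\delta_{ij}^{a'}\quad\text{on }H_\nu/\ell^\nu.
\end{equation}

Put $\mathcal S_\nu=\mathcal S/\fm_{\mathcal S}^\nu$. The operators $\delta_{ij}(1+\lambda_iU_{ij})^{-1}$ define a second action of $\Delta$ on $H_\nu\otimes_\Lambda\mathcal S_\nu$. It agrees with the first action modulo $\fm_{\mathcal S}$, so the module is free over $\mathcal S_\nu[\Delta]$ for it as well. Take coinvariants for the second action, and then invariants under $S_n^h$. Since $\ell>n$, the result is free over $\mathcal S_\nu$. Modulo the $\lambda_i$, averaging over $S_n^h$ is the projection from Iwahori level to maximal level. So the result reduces to $H/\fm_\Lambda^\nu$, and its rank is independent of $\nu$.

In the limit we obtain a finite free $\mathcal S$-module $H_*$ with $H_*/(\lambda_i)=H$. It carries a pseudocharacter $T$ of $\Gamma_*^0$, which is conjugate self-dual and satisfies \eqref{eq:ord}. By \eqref{eq:lgc},
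\begin{equation}\label{eq:Trel}
T(\varphi_i^a\tau_i)=T(\varphi_i^a)+\lambda_iT(\varphi_i^{a+1})\qquad(a\ge0).
\end{equation}

\smallskip
\emph{Step 5: comparing the two families.} Let $\mathbb T$ be the $B$-algebra generated by the values of $T$ on $H_*\otimes_{\mathcal S}B$. It is finite and torsion-free over $B$. Since $r_2$ occurs in $H$, there is a prime $\mathfrak P_2$ of $\mathbb T$ above $\fp_2$ at which $T=\tr r_2$. Let $B'$ be the quotient of $\mathbb T$ by a minimal prime contained in $\mathfrak P_2$. This is a domain, finite over $B$ and containing it.

We claim that $T=\tr r_B$ in $B'$. It suffices to check this in the completed local ring at $\mathfrak P_2$, where $T$ is the trace of a deformation $r'$ of $r_2$. The matrix $r'(\varphi_i)$ has distinct eigenvalues and commutes with $r'(\tau_i)$. So \eqref{eq:Trel} gives $r'(\tau_i)=1+\lambda_ir'(\varphi_i)$.

Suppose that $r'\equiv r_B$ modulo $\mathfrak P_2^j$, with $j\ge1$. Their difference modulo $\mathfrak P_2^{j+1}$ is a cocycle with values in a sum of copies of $\ad r_2$. Its class extends to $\Gamma_*$, because both traces are conjugate self-dual. It vanishes on each $\tau_i$, because $\lambda_i\in\mathfrak P_2$. So it comes from $\Gamma_\Sigma$. Both representations satisfy \eqref{eq:ord} with the same weight, so the class is zero by Lemma \ref{lem:rigid}. The claim follows by induction on $j$.

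Finally, choose a prime of $B'$ above $\fp_1$. It lies in the support of $H_*\otimes_{\mathcal S}B/\fp_1=H\otimes_\Lambda\OO_1$. Hence $\tr r_1$ is a system of Hecke eigenvalues on this module. In case (1), it is therefore classical. In case (2), the module is $(H/\fm_\Lambda)\otimes_kk[[t]]$. So $\tr r_1$ takes values in $k$, and the absolutely irreducible representation $r_1$ has finite image.
\end{proof}

\subsection{The degree of the ordinary family}\label{sec:degree}

From now on, $\ell$ is large enough that the results above hold in every rank up to $2^{4n^2+1}$. Let $(F,\bar r)$ be good. Let $S=\Sigma\sqcup R$, where $R$ is a nonempty finite set of finite places that split completely in $F(\bar r,\zeta_\ell)$. Assume that $\bar r$ is unramified outside $S$, and put $\Gamma=\Gamma_S$.

Let $P$ be the universal deformation ring of the pseudocharacter $\tr\bar r$ of $\Gamma^0$. Define a closed set $Z\subset\Spec P\hot\Lambda$ by three conditions on the pseudocharacter:
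\begin{itemize}
\item it is conjugate self-dual with multiplier $\varepsilon^{1-n}$;
\item at $S_\ell$, it satisfies the first equation of \eqref{eq:ord};
\item at $S_3$, it satisfies the first equation of \eqref{eq:st} with $u=q_v$, and $\tau_v$ is unipotent.
\end{itemize}
Let $\eta$ be the generic point of $\Spec\Lambda/\varpi$.

\begin{lemma}\label{lem:finite}
The set $Z$ is finite over $\Lambda$. There is an open neighborhood $U$ of $\eta$ in $\Spec\Lambda$ over which every point of $Z$ is absolutely irreducible on $G_\infty$.
\end{lemma}

\begin{proof}
Suppose that $Z$ is not finite over $\Lambda$. Then there is a semisimple representation $\sigma$ of $G_F$, over a finite extension of $k((t))$, that lies in $Z$ and has trivial weight and infinite image. Inertia above $\ell$ acts unipotently on $\sigma$, so $\det\sigma$ has finite order by class field theory. Above $3$, Frobenius has a single eigenvalue, which must then be a root of unity. Since we are in characteristic $\ell$, the decomposition groups above $3$ have finite image. So do all inertia groups away from $\ell$.

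Let $V$ be the induction of $\sigma$ to $G_{F^+}$. If the Zariski closure of its image had a torus as identity component, then the image would be finite, again by class field theory. So we may form $\rho_V$ as in \eqref{eq:rho}, and $\rho_V$ has infinite image. Apply Proposition \ref{prop:pot} to its reduction, with $M=F^+$, taking $L$ large enough that $\rho_V$ becomes trivial above $3$. Over the resulting field, $\rho_V$ satisfies the hypotheses of Proposition \ref{prop:lift}(2). This is a contradiction.

Now take a point of $Z$ above $\eta$, with semisimple representation $\sigma$. Put $F'=F(\zeta_\ell)$, in which $\Sigma$ splits completely. Suppose that $\sigma|_{G_{F'}}$ has a constituent $\sigma'$ of dimension $a$, with $0<a<n$. The character $\psi=(\det\sigma')^n(\det\sigma)^{-a}$ is trivial on the decomposition groups above $3$. On inertia at a place $v'$ of $F'$ above $v\in S_\ell$, it equals $\prod_i\psi_{v,i}^{m_{v',i}}$, with all $m_{v',i}\in\{\pm a,\pm(n-a)\}$.

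Let $x\in F'$ generate a power of a prime above $3$. The product formula for $\psi$ and the independence of the $\psi_{v,i}$ give a relation
\[
\prod_{\gamma\in\Gal(F'/F^+)}\gamma(x)^{m_\gamma}=1
\]
in which every $m_\gamma$ is nonzero. This is impossible, because the $\gamma(x)$ are supported at distinct primes. So $\sigma$ is irreducible on $G_{F'}$. It is then irreducible on $G_\infty$, since $G_{F'}/G_\infty$ is pro-$\ell$ and $\ell>n$. The reducible locus is closed and finite over $\Lambda$, so we may take $U$ to be the complement of its image.
\end{proof}

Shrink $U$ so that $\psi_{v,i}/\psi_{v,j}\ne1,\varepsilon$ on it for all $i\ne j$. Over $U$, let $Y$ be the closed subscheme of the absolutely irreducible locus of $\Spec P\hot\Lambda$ on which the representation is polarized, satisfies \eqref{eq:ord} at $S_\ell$, and is Steinberg at $S_3$. There is no condition at $R$. By Lemma \ref{lem:finite}, $Y$ is finite over $U$. Let $\deg Y$ be its generic rank.

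\begin{proposition}\label{prop:degree}
We have $\deg Y\le\bigl(|\Delta_F|\prod_{v\in S}q_v\bigr)^C$, where $C$ depends only on $n$ and $[F:\Q]$.
\end{proposition}

\begin{proof}
We may enlarge $\OO$. Let $Y^\chi\subset Y$ be defined by the conditions $\cT_v^\chi$ for $v\in R$, and choose a dominant weight $\kappa\in U$. Every point of the fiber $Y^\chi_\kappa$ is automorphic by Proposition \ref{prop:lift}, and this fiber is reduced by Lemma \ref{lem:rigid}. The corresponding automorphic representations are unramified above $\ell$, and hence ordinary \cite[\S2.1]{BLGGT}. So they occur in the Hida module of $G$ with twisted Iwahori level at $R$.

It follows that $\deg Y^\chi$ is at most the rank of that module. This rank is at most the class number of $G$ at pro-$\ell$ Iwahori level above $\ell$ and Iwahori level at $R$. Finite subgroups of $G(F^+)$ have bounded order, so the mass formula \cite{Pra} bounds the class number by $(|\Delta_F|\prod_{v\in S}q_v)^C$. It remains to show that
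\begin{equation}\label{eq:compare}
\deg Y\le\mu\deg Y^\chi,\qquad\mu=\prod_{v\in R}(q_v+1)^{n^2}.
\end{equation}

Write $e$ for Hilbert--Samuel multiplicity. Then $\deg Y=\sum_{y\mid\eta}e(\varpi;\OO_{Y,y})[k(y):k(\eta)]$, with multiplicities taken in dimension one. The same formula holds for $Y^\chi$. So we may compare at one point $y$ above $\eta$.

Specialize $y$ to a point $x\in Y$ whose residue field is a local field. Let $\cR$ be the deformation ring of the representation $r_x$ over a Cohen ring of $k(x)$, with the local conditions defining $Y$ and with frames at $S$. It is a power series ring in $1+n^2|S|$ variables over $\widehat\OO_{Y,x}$, as in \cite[Proposition 3.41]{BIP}. By Lemma \ref{lem:finite}, $H^0(F^+,\ad r_x(1))=0$. The usual presentation over the local lifting rings \cite[\S\S2.2--2.3]{CHT} therefore gives
\[
\cR=\widetilde\cR/(f_1,\dots,f_j),\qquad\dim\widetilde\cR-j=\dim\Lambda+n^2|S|.
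\]
Here $\widetilde\cR$ is a power series ring over a completed local ring of $\prod_{v\in S_3}\cT_v^{\rm St}\times\prod_{v\in R}\cT_v$, since the ordinary condition is smooth at $x$. Thus $\widetilde\cR$ is $\OO$-flat and equidimensional, and $\widetilde\cR[1/\ell]$ is Cohen--Macaulay.

Imposing $\cT_v^\chi$ at $R$ gives quotients $\widetilde\cR^\chi$ and $\cR^\chi$. By Lemma \ref{lem:lattice}, $r_x$ is conjugate to a representation that is residually trivial at $R$. The properties of $\cT_v$ and $\cT_v^\chi$ listed earlier then give an inequality of cycles $[\widetilde\cR/\varpi]\le\mu[\widetilde\cR^\chi/\varpi]$.

Localize all these rings at a prime of $\cR$ that is minimal over $y$. By the dimension formula, $(f_1,\dots,f_j,\varpi)$ is a system of parameters of the localized ring $\widetilde\cR$. The associativity formula for multiplicities gives
\[
e(\varpi;\cR)=e(f,\varpi;\widetilde\cR)=e(f;\widetilde\cR/\varpi)\le\mu\,e(f;\widetilde\cR^\chi/\varpi)=\mu\,e(f,\varpi;\widetilde\cR^\chi)\le\mu\,e(\varpi;\cR^\chi).
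\]
The first equality uses that $\widetilde\cR[1/\ell]$ is Cohen--Macaulay. The last inequality uses that the multiplicity of a parameter ideal is at most its colength. The flat map from $\OO_{Y,y}$ to the localized $\cR$ scales the multiplicities for $Y$ and $Y^\chi$ by the same factor. This proves \eqref{eq:compare}.
\end{proof}

\subsection{The congruence bound}

We keep the notation of \S\ref{sec:degree}. The representations in the next result need not be ordinary, or even de Rham.

\begin{proposition}\label{prop:cover}
Let $g_1,\dots,g_a\in G_F$. Consider the polarized lifts $r$ of $\bar r$ over $\OO$ that are unramified outside $S$, are absolutely irreducible over $\OO[1/\ell]$, and satisfy
\begin{equation}\label{eq:near}
r(G_v)\subset1+\varpi\sum_i\OO\,r(g_i)\qquad\text{for all }v\in\Sigma.
\end{equation}
For every $J\ge1$, their traces fall into at most $|k|^{CJ}\deg Y$ classes modulo $\varpi^J$, where $C$ depends only on $n$, $a$ and $[F:\Q]$.
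\end{proposition}

We need two lemmas. The first is essentially due to Oesterl\'e \cite{Oes}.

\begin{lemma}\label{lem:oes}
Let $A$ be a complete Noetherian local $\OO$-algebra with residue field $k$. Suppose that $A$ is $\OO$-flat and equidimensional of dimension $m+1$. Then the points $A\to\OO$ have at most $e(A)|k|^{m(J-1)}$ distinct reductions modulo $\varpi^J$.
\end{lemma}

\begin{proof}
We use induction on $J$, the case $J=1$ being trivial. Each point extends to the chart $A[\fm_A/\varpi]$ of the blowup. The special fiber $V$ of this chart is an affine scheme of dimension $m$ and degree at most $e(A)$. Intersect $V$ with $m$ general linear combinations of the polynomials $X_i^{|k|}-X_i$, where the $X_i$ are the coordinates. B\'ezout's theorem gives $\sum_{y\in V(k)}e(\OO_{V,y})\le e(A)|k|^m$.

The completed local ring $A_y$ of the chart at $y$ satisfies the hypotheses of the lemma, and $e(A_y)\le e(\OO_{V,y})$. A point of $A_y$ modulo $\varpi^{J-1}$ determines the corresponding point of $A$ modulo $\varpi^J$. The induction step follows by summing over $y$.
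\end{proof}

Put $d_v=0$ for $v\in S_3$. For $v\in\Sigma$, the maximal pro-$\ell$ quotient of $G_v$ is the quotient of a free pro-$\ell$ group $\Phi_v$ on $d_v+2$ generators by one relator $\omega_v$. For $v\in S_3$ we take the generators to be $\varphi_v$ and $\tau_v$.

Choose generators of $\Gamma$ consisting of one complex conjugation for each real place of $F^+$ and $m$ further elements. Put $\Delta=\Gal(F(\bar r,\zeta_\ell)/F^+)$. Form the corresponding free product of groups $\Z/2$ and $\Z$, and take the pro-$\ell$ completion of the kernel of its map to $\Delta$. This gives a profinite group $\Phi$ with a surjection to $\Gamma$. Lift each map $\Phi_v\to\Gamma$ to $\Phi$.

\begin{lemma}\label{lem:pres}
The kernel of $\Phi\to\Gamma$ is normally generated by the $\omega_v$ for $v\in\Sigma$ together with $m-1-|\Sigma|$ other elements.
\end{lemma}

\begin{proof}
Let $\mathcal N$ be the largest quotient of this kernel that is an $\mathbb F_\ell[\Delta]$-module. For a finite $\mathbb F_\ell[\Delta]$-module $A$ we have $H^2(\Phi,A)=0$, so there is an exact sequence
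\[
0\to H^1(\Gamma,A)\to H^1(\Phi,A)\to\Hom_\Delta(\mathcal N,A)\to H^2(\Gamma,A)\to0.
\]
The cohomology of $\Gamma$ agrees with that of $G_{F^+,S}$ \cite[Corollary 10.4.8]{NSW}. Put $a^-=\sum_{v\mid\infty}\dim A^{c_v=-1}$. The Euler characteristic of $A$ is $-a^-$ for $\Gamma$, by Tate's formula. For $\Phi$ it is $(1-m)\dim A-a^-$. So $\dim\Hom_\Delta(\mathcal N,A)=(m-1)\dim A$ for all $A$, and $\mathcal N$ is free of rank $m-1$.

Evaluation at the $\omega_v$ is the composite
\[
\Hom_\Delta(\mathcal N,A)\to H^2(\Gamma,A)\to\bigoplus_{v\in\Sigma}H^2(G_v,A)\cong A^{|\Sigma|}.
\]
Since $R$ is nonempty, this map is surjective by Poitou--Tate duality. So the $\omega_v$ are part of a basis of $\mathcal N$. Lifts of a basis normally generate the kernel.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cover}]
Let $\Gamma'$ be the quotient of $\Phi$ by the $m-1-|\Sigma|$ other relators only, and lift the $g_i$ to it. Introduce a variable $s_{\gamma,i}$ for each generator $\gamma$ of each $\Phi_v$ and each $i\le a$. Introduce also a variable $u_v$ for each $v\in S_3$. Put $\Lambda'=\Lambda[[s_{\gamma,i},u_v-1]]$. Its dimension is bounded in terms of $n$, $a$ and $[F:\Q]$.

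For $v\in S_\ell$, put $W_v=R_v^{\rm ord}$. For $v\in S_3$, take the closure of the solutions $(\varphi,\tau,u)$ of \eqref{eq:st} with $u$ generic, and let $W_v$ be its completed local ring at $(1,1,1)$ over $k$. This ring is equidimensional of relative dimension $n^2+1$. In both cases, $W_v$ carries a representation $y_v$ of $\Phi_v$. It also has an $\OO$-point at which $y_v$ is trivial, and at which the weight is trivial or $u_v=1$.

Let $\cR$ be the $\Lambda'$-algebra that classifies a polarized lift $r$ of $\bar r$ to $\Gamma'$, together with a point of each $W_v$, subject to
\begin{equation}\label{eq:perturb}
y_v(\gamma)=r(\gamma)-\sum_is_{\gamma,i}\,r(g_i)\qquad\text{for each generator $\gamma$ of each }\Phi_v.
\end{equation}
By \eqref{eq:near}, every representation in the statement gives an $\OO$-point of $\cR$ at which all the $y_v$ are trivial.

Let $d=[F^+:\Q]$. Polarized lifts to $\Phi$ have $mn^2+dn(n+1)/2$ parameters. Leaving out the $s_{\gamma,i}$, the number of parameters of $\cR$ minus the number of equations is
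\begin{multline*}
mn^2+\frac{dn(n+1)}2-(m-1-|\Sigma|)n^2+|S_3|\\+\sum_{v\in\Sigma}\Bigl(n^2+\frac{d_vn(n+1)}2-(d_v+2)n^2\Bigr)=n^2+dn+|S_3|.
\end{multline*}
So every irreducible component of $\cR$ has dimension at least $\dim\Lambda'+n^2$.

Let $P'$ be the universal pseudodeformation ring for $\Gamma'^0$. Take the reduced union of the components of $\cR$ that pass through our points, and let $A$ be the image of $P'\hot\Lambda'$ in it. At an absolutely irreducible point, the fiber of $\Spec\cR\to\Spec P'\hot\Lambda'$ lies in one conjugacy class, so it has dimension at most $n^2$. Hence every component of $A$ has dimension at least $\dim\Lambda'$.

The formula $\gamma\mapsto\gamma-\sum_is_{\gamma,i}g_i$ defines a homomorphism $\Phi_v\to\Lambda'[[\Gamma'^0]]^\times$, and $y_v$ is its composite with $r$. So each matrix equation satisfied by $y_v$ says that $r(\xi)=0$ for a certain $\xi\in\Lambda'[[\Gamma'^0]]$. It gives the identities $\tr r(\xi g)=0$ in $A$, for all $g$. The equations for characteristic polynomials also hold in $A$.

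Now set $s_{\gamma,i}=0$ and $u_v=q_v$. These identities then say that the pseudocharacter kills the $\omega_v$, so that it factors through $\Gamma^0$. They also say that it satisfies \eqref{eq:ord} and \eqref{eq:st}. So the quotient $\overline A=A/(s_{\gamma,i},u_v-q_v)$ is supported on $Z$, and it is finite over $\Lambda$ by Lemma \ref{lem:finite}. Therefore $A$ is finite over $\Lambda'$. By the bound on dimensions, $A$ is torsion-free over $\Lambda'$.

The generic fiber of $\overline A$ over $\Lambda$ lies in the absolutely irreducible locus. There the trace identities are equivalent to the matrix equations. The sign of the polarization is constant on the irreducible locus of each component of $A$. So this generic fiber is a closed subscheme of the generic fiber of $Y$, and
\[
e(A)\le\operatorname{rank}_{\Lambda'}A\le\deg Y.
\]
The proposition now follows from Lemma \ref{lem:oes}.
\end{proof}

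\subsection{The conductor bound}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $\ell$ large in terms of $b$, and take $\OO=\Z_\ell[\sqrt\ell]$. In this proof, ``bounded'' means bounded in terms of $w$ and $b$. We may multiply $N$ by a fixed integer. So we assume that $6\ell\mid N$, and that $E$ and the fixed fields below are unramified outside $N$. A number field of bounded degree that is unramified outside $N$ has discriminant at most $N^C$. There are at most $N^C$ such fields \cite{Sch}.

Let $V\in\mathcal M_{w,b}(N)$, and let $H$ be the Zariski closure of its image. If $H^\circ$ is a torus, let $W$ be the trivial representation. Otherwise, define $W$, $n$ and $\rho=\rho_V$ as in \S\ref{sec:W}. We first show that there are at most $N^C$ possibilities for $W$. We may assume that $W$ is nontrivial and that $n$ is fixed.

By Lemma \ref{lem:lattice}, we may take $\rho$ to have values in $\GSp_n(\OO)$. Let $M_0$ be the field of Proposition \ref{prop:pot} for $M=\Q$, and let $\cA$ be the $\OO$-span of $\rho(G_{M_0(i)})$. The order $\cA$ may have very large index in $M_n(\OO)$, but the ring $\cA/\varpi\cA$ has bounded size. Let $L$ be the smallest Galois extension of $\Q$ containing $M_0K_0$ over which both $\bar\rho$ and the map $G_{M_0(i)}\to(\cA/\varpi\cA)^\times$ are trivial. It has bounded degree and is unramified outside $N$. So there are at most $N^C$ pairs $(L,\bar\rho)$, and we fix one.

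Choose $F^+$ by Proposition \ref{prop:pot}, and let $S$ be the set of its places dividing $N$. By linear disjointness, we may choose boundedly many $g_i\in G_F$ that represent all of $\Gal(L/M_0(i))$. These choices depend only on $(L,\bar\rho)$. The $\rho(g_i)$ span $\cA$, by Nakayama's lemma. For $v\in S$ we have $G_v\subset G_L$, so $\rho(G_v)\subset1+\varpi\cA$. Thus \eqref{eq:near} holds. Propositions \ref{prop:degree} and \ref{prop:cover} show that the functions $\tr\rho|_{G_F}$ fall into at most $(N\ell^J)^C$ classes modulo $\varpi^J$.

Suppose that two such representations $\rho$ and $\rho'$ have different traces on $G_F$. By Faltings' lemma \cite{Fal}, there is a Galois extension of $F$, of bounded degree and unramified outside $N$, with the following property: any set of primes not dividing $N$ that represents all its conjugacy classes contains a prime at which the traces differ. By \cite{LMO}, we may take these primes to have norm at most $N^C$. To keep them prime to $N$, first enlarge the extension so that it ramifies at every prime dividing $N$.

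Now $W$ is a subrepresentation of a bounded exterior power of $V\otimes V^\vee$. By the Weil conjectures, the difference of the two traces at such a prime is an algebraic number of bounded degree and logarithmic height $O(\log N)$. When it is nonzero, its valuation is therefore $O(\log N)$. So distinct traces remain distinct modulo $\varpi^J$ for some $J=O(\log N)$. This leaves at most $N^C$ possibilities for $\rho|_{G_F}$. Each gives boundedly many $W$, because $W$ is a constituent of $\operatorname{Ind}_F^\Q(\rho|_{G_F})\otimes(T_\ell E(-n/2))^\vee$.

It remains to recover $V$ from $W$. Let $K'$ be the field cut out by the reduction modulo $3$ of $H^w(X_{\overline\Q},\Z_3)/{\rm tors}$. There are at most $N^C$ possibilities for $K'$. If $p\nmid N$ splits completely in $K'$, then the eigenvalues of Frobenius at $p$ lie in the torsion-free group $1+3\overline\Z_3$. So this Frobenius element lies in $H^\circ$, and hence $G_{K'}$ maps into $H^\circ$.

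The pair $(W,K')$ determines the map $G_{K'}\to H^\circ_{\rm ad}$. Let $\sigma$ be an absolutely irreducible constituent of $V|_{G_{K'}}$. It is defined over a fixed finite extension of $\Q_\ell$. Its projectivization is a projective representation of $H^\circ_{\rm ad}$ of dimension at most $b$, so there are boundedly many possibilities for it. The character $\det\sigma$ is Hodge--Tate, with bounded weights.

The projectivization and these weights determine $\sigma$ up to twisting by a character of finite order. That character has bounded order and is unramified outside $N$, so there are at most $N^C$ choices for it. Hence there are at most $N^C$ possibilities for $V|_{G_{K'}}$. Each gives boundedly many $V$, since $V$ is a summand of $\operatorname{Ind}_{K'}^\Q(V|_{G_{K'}})$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:av}]
Put $N=2|\Delta_K|\prod_{\fp\in S}{\rm N}\fp$. If $A/K$ has good reduction outside $S$, then its Weil restriction $A'$ to $\Q$ extends to an abelian scheme over $\Z[1/N]$. By Faltings' isogeny theorem, the isogeny class of $A'$ is determined by an element of $\mathcal M_{1,2gd}(N)$. The variety $A$ is an isogeny factor of $A'_K$, which has at most $2^{gd}$ isogeny factors. This proves (1).

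For (2), apply (1) to each of the $(2X)^{O_d(1)}$ sets $S$ with $\prod_{\fp\in S}{\rm N}\fp\le X$.
\end{proof}

\end{document}
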